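\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ent}{ent}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Square ice with arbitrary slopes]{Scaling limits of the square ice height function with arbitrary slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bulk of a large random skew plane partition is a determinantal process whose height fluctuations are Gaussian. This paper treats the corresponding crystal surface on the body-centered cubic lattice, known as square ice, which is not a free fermion model. It is proved that at every non-extremal slope the height function converges to a Gaussian free field. No exact solution is used. The main tool is a random walk representation of covariances for this integer-valued model, obtained from the tower moves of Luby, Randall and Sinclair.
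\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
\subsubsection{Stepped surfaces and square ice}
A skew plane partition is a stack of cubes, and its boundary is a model for the surface of a cubic crystal. Near a point of the disordered region this surface is described by the incomplete beta kernel \cite{OR}. Mkrtchyan \cite{M} showed that this holds for piecewise linear back walls of arbitrary slopes, and Aggarwal \cite{Ag} proved it for uniform lozenge tilings of general domains. Thus the bulk is always described by one family of translation invariant Gibbs measures, indexed by the slope.

If the cubic lattice is replaced by the body-centered cubic lattice, the surface is given by a \emph{height function}
\[
h:\Z^2\to\Z,\qquad |h(x)-h(y)|=1\ \text{ for neighbors }x,y,\qquad h(x)\equiv x_1+x_2 \pmod 2 .
\]
The increments of $h$, drawn as arrows on the dual edges, form a \emph{configuration} $\eta$ of the six-vertex model with all weights equal to $1$. This model is square ice. With domain wall boundary conditions it is the uniform measure on alternating sign matrices. For every slope $s\in(-1,1)^2$ there is a unique ergodic Gibbs measure $\mu_s$ on configurations with $\E(h(x)-h(0))=s\cdot x$ \cite{Sh}.

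\subsubsection{The scaling limit; cases studied before}
For lozenge tilings and other dimer models, the height function in a liquid Gibbs state converges to a Gaussian free field; see \cite{KOS,Ke}. Recent results in bounded domains include \cite{BGG,Hu}. All of this rests on determinants or on explicit product formulas. The Gaussian limit is expected to be a general property of rough crystal surfaces, but for discrete surfaces without such formulas few cases are known.

Giuliani, Mastropietro and Toninelli \cite{GMT} treated small perturbations of dimer models, including the six-vertex model near its free fermion point. Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} treated the six-vertex model with $-1\le\Delta\le-\frac12$ at slope zero. Square ice has $\Delta=\frac12$. At slope zero it is delocalized \cite{CPST} with logarithmic variance \cite{DHLRR}, and the proofs use the symmetries of that slope. I know of no earlier determination of its scaling limit at any nonzero slope.

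\subsection{Main results}
For $\varphi\in C_c^\infty(\R^2)$ with $\int\varphi=0$, set
\[
\Phi_L(\varphi)=L^{-2}\sum_{x\in\Z^2}\varphi(x/L)\,\bigl(h(x)-h(0)-s\cdot x\bigr).
\]

\begin{theorem}\label{thm:main}
For every $s\in(-1,1)^2$ there is a positive definite matrix $S=S(s)$ with the following property. Under $\mu_s$, for every $\varphi$ as above, $\Phi_L(\varphi)$ converges in distribution as $L\to\infty$ to a centered Gaussian variable of variance
\begin{equation}\label{eq:var}
v(\varphi)=\int_{\R^2}\frac{|\hat\varphi(\xi)|^2}{\xi\cdot S\xi}\,\frac{d\xi}{(2\pi)^2}.
\end{equation}
Moreover $\Var\Phi_L(\varphi)\to v(\varphi)$.
\end{theorem}

Since $\Phi_L$ is linear in $\varphi$, the convergence holds jointly for finitely many test functions. In other words, the height function converges to the Gaussian free field of the operator $-\dv S\nabla$. The matrix $S$ is given by the variational formula \eqref{eq:S}. It is expected to be the Hessian of the surface tension, but that is not proved here. Other vertex weights and curved limit shapes are not treated.

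The proof establishes the following facts.
\begin{enumerate}
\item Variances are controlled by the Dirichlet form of a reversible random walk whose states are the moves of a Markov chain on height functions.
\item This walk has a nondegenerate effective conductivity at every slope.
\item Correlations of local observables at distance $M$ are $o(1/\log M)$.
\end{enumerate}

For real-valued heights with uniformly convex interactions, the representation in (1) is due to Helffer and Sj\"ostrand \cite{HS}, and it was used to obtain the Gaussian free field in \cite{NS,GOS}. It relies on the invariance of the measure under an infinitesimal vertical shift, which an integer-valued surface does not have. The substitute used here is the observation of Luby, Randall and Sinclair \cite{LRS} that their tower moves give the volume no drift. For lozenge tilings this property was exploited in \cite{LT}. Discrete Bochner identities were used for spectral gaps in \cite{BCDP}, and the approximation of closed forms by local ones follows an idea of Varadhan \cite{V}.

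\subsection{Outline of the structure of the paper}
Section \ref{sec:walk} constructs the random walk and compares its Dirichlet form with that of $\Z^2$. Section \ref{sec:corr} proves the decay of correlations, which is needed because the number of available moves fluctuates. Section \ref{sec:limit} proves Theorem \ref{thm:main} by Stein's method. Two technical results are kept separate from the main argument: tail estimates in Appendix \ref{app:tails}, and the description of closed forms in Appendix \ref{app:closed}.

\subsection{Quoted results and conventions}
Fix $s$ and write $\mu=\mu_s$. The following results are used.

\begin{enumerate}[(F1)]
\item (\cite[Chapters 6, 8, 9]{Sh}, applied to $(h(x)-\mathbf 1_{x\text{ odd}})/2$.) The measure $\mu_s$ is tail trivial. It is the unique maximizer of the specific entropy among translation invariant measures of slope $s$. The maximum $\ent(s)\ge0$ is strictly concave on $(-1,1)^2$. Extendable boundary values on a $b\times b$ square that lie within $\epsilon b$ of a plane of slope $t\in(-1,1)^2$ have $\exp((\ent(t)+o(1))b^2)$ extensions, as $b\to\infty$ and $\epsilon\to0$.
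\item (\cite{KL}.) If $f,g,H,K\ge0$ on $\Z^n$ satisfy $f(x)g(y)\le H(\lfloor\frac{x+y}2\rfloor)K(\lceil\frac{x+y}2\rceil)$ for all $x,y$, then $\sum f\sum g\le\sum H\sum K$.
\end{enumerate}

In the variables $(h(x)-\mathbf 1_{x\text{ odd}})/2$, the two rounded midpoints of two height functions are height functions. So (F2) implies that, given boundary values, the law of $h(x)$ is log-concave on a coset of $2\Z$.

For even $N$ choose $s_N\to s$ with $Ns_N\in(2\Z)^2$. Let $\Omega_N$ be the set of configurations on the torus with $h(x+Ne_i)=h(x)+Ns_N\cdot e_i$. By (F1), the uniform measure on $\Omega_N$ converges locally to $\mu$. \emph{Throughout, $N\to\infty$ first and $L\to\infty$ afterwards}, and $o(1)$ refers to this iterated limit. A random variable is called \emph{tame} if its moments of all orders are bounded uniformly in $N$ and in its location.

\section{A random walk representation of the variance}\label{sec:walk}

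\subsection{Bricks and moves}
A \emph{brick} is a pair $(x,n)\in\Z^2\times\Z$ with $n\equiv x_1+x_2\pmod 2$. Order the bricks by the relations $(x,n)<(y,n+1)$ for neighbors $x,y$. A height function is identified with the order ideal $\{(x,n):n\le h(x)\}$. On the torus, bricks are identified under the period translations. Since $|s_N|_\infty<1$, this still gives a partial order, with the same covering relations for large $N$.

A \emph{chain} of length $\ell\ge1$ is a set $T=\{(x+je,n+j):0\le j<\ell\}$ with $e\in\{\pm e_1,\pm e_2\}$. A \emph{move} $m=(\eta,T)$ consists of a configuration and a chain of absent bricks whose addition gives a configuration $\eta^T$. The move \emph{leaves} $\eta$ and \emph{enters} $\eta^T$. Its \emph{position} $x(m)$ is the site of its lowest brick, which is a local minimum of $h$. Moves of length $1$ are called \emph{flips}. Set
\[
r(m)=\begin{cases}2,&\ell(m)=1,\\ 1/\ell(m),&\ell(m)\ge2,\end{cases}
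\qquad \kappa(m)=r(m)\ell(m).
\]
Note that $r$ decreases with the length.

Two finite state spaces will be used, each with its uniform measure. The first is $\Omega_N$. The second is the \emph{pinned} space $\Omega_N^o$ of height functions on the torus with $h(o)\in\{0,2\}$, where $o$ is an even site. It consists of two copies of $\Omega_N$ and is connected by flips. In either space let $\pi$ be the probability of one state, and consider only moves that stay in the space. For a function $F$ of the state and functions $z,w$ of a move, define
\begin{gather*}
\nabla F(m)=\frac{F(\eta^T)-F(\eta)}{\ell(m)},\qquad
\dv z(\eta)=\sum_{m\text{ leaves }\eta}\kappa z-\sum_{m\text{ enters }\eta}\kappa z,\\
\langle z,w\rangle=\pi\sum_m\kappa\ell\,zw .
\end{gather*}
Then $\E[F\dv z]=-\langle z,\nabla F\rangle$. The operator $\dv\nabla$ generates the reversible chain that makes or undoes each move $m$ at rate $r(m)$.

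\begin{lemma}[cf.\ \cite{LRS}]\label{lem:drift}
On $\Omega_N$, $\dv 1=0$.
\end{lemma}

\begin{proof}
Let $\nu(y)$ be the number of neighbors of $y$ that are lower than $y$. Suppose $y-e$ is the only one. Then the two neighbors of $y-e$ in the perpendicular direction have height $h(y)$, so the only possible lower neighbor of $y-e$ is $y-2e$. Continuing in this way, we see that the moves leaving $\eta$ correspond, through their top sites, to the sites with $\nu(y)\le1$. For such a move $\kappa=2-\nu(y)$. Likewise, the moves entering $\eta$ correspond to the sites with $\nu(y)\ge3$, and $\kappa=\nu(y)-2$. Hence $\dv1=\sum_y(2-\nu(y))$. This is zero because there are twice as many edges as sites.
\end{proof}

\subsection{The quadratic form $Q$}
A \emph{cell} consists of two paths of moves with the same endpoints, and is of one of the following kinds.
\begin{itemize}
\item A \emph{square}. Disjoint chains $T_1,T_2$ can be added to the same configuration, and the paths are $T_1,T_2$ and $T_2,T_1$.
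\item A \emph{triangle}. A chain $T$ is added either at once or as a lower part $T_1$ followed by an upper part $T_2$.
\item A \emph{fork}. Chains $T_1,T_2$ of length at least $2$ can be added to the same configuration and share only their lowest brick. The paths are $T_1,\,T_2\setminus T_1$ and $T_2,\,T_1\setminus T_2$.
\item A \emph{reversed fork}. This is the same with the order reversed, so that $T_1,T_2$ enter the same configuration and share only their top brick.
\end{itemize}
In each case the \emph{weight} of the cell is $r(T_1)r(T_2)$. Let $\curl z$ be the difference of the sums of $\ell z$ along the two paths. Clearly $\curl\nabla F=0$ and $\curl1=0$. Define
\begin{equation}\label{eq:Q}
Q(z)=\E(\dv z)^2+\pi\sum_{\text{cells}}\text{weight}\cdot(\curl z)^2,
\end{equation}
and let $Q(z,w)$ be the associated bilinear form.

\begin{proposition}\label{prop:bochner}
There are coefficients $c,k\ge0$ such that
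\begin{equation}\label{eq:markov}
Q(z)=\pi\sum_{\{m,m'\}}c(m,m')\bigl(z(m)-z(m')\bigr)^2+\pi\sum_m k(m)z(m)^2 .
\end{equation}
They have the following properties.
\begin{enumerate}[(a)]
\item If $m,m'$ are opposite sides of a square whose other two sides have chain $T'$, then $c(m,m')=r(T')\kappa(m)\ell(m)$. Such a pair is called \emph{parallel}.
\item Any other pair with $c>0$ is called \emph{local}. It either lies in a triangle or a fork of either kind, or consists of consecutive moves that do not commute.
\item If $m'$ is the first or the last flip of a move $m$ of length $\ell\ge2$, then $c(m,m')\ge2/\ell$.
\item On $\Omega_N$, $k=0$. On $\Omega_N^o$, $k(m)\ge2$ for every flip that makes the brick $(o,4)$ addable or makes the brick $(o,0)$ cease to be removable.
\end{enumerate}
\end{proposition}

\begin{proof}
Expand \eqref{eq:Q} in the variables $\zeta=\ell z$. In $\E(\dv z)^2$, two distinct moves that leave the same state, or enter the same state, give the cross term $+2\pi rr'\zeta\zeta'$. Two consecutive moves give $-2\pi rr'\zeta\zeta'$. In $(\curl z)^2$ the cross term is positive for two moves on the same path and negative otherwise. We claim that every off-diagonal coefficient of $Q$ is nonpositive.

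Take two moves that leave the same state. If they share a brick, they share all absent bricks below it. So they are disjoint, are nested, or share only their lowest brick. Accordingly they lie in a square, a triangle or a fork. Since $r$ is decreasing, the weight of that cell is at least $rr'$, so the total coefficient is nonpositive. The same holds for two moves that enter the same state.

Now take consecutive moves, with chains $A$ and then $B$. A cell containing them has weight at most $rr'$, so it suffices to show that there is at most one such cell. The kind of the cell can be read off from the order relations:
\begin{itemize}
\item in a square, no brick of $B$ is above a brick of $A$;
\item in a triangle, all of $B$ is above all of $A$;
\item in a fork, $|A|\ge2$ and all of $B$ is above the lowest brick of $A$ and no other;
\item in a reversed fork, $|B|\ge2$ and only the top brick of $B$ is above bricks of $A$.
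\end{itemize}
These cases exclude each other, and the kind determines the cell. This proves the claim.

The space $\Omega_N^o$ is closed under unions and intersections of ideals, and it contains every ideal lying between two of its elements. So the argument applies there too, with the same coefficients.

The claim gives \eqref{eq:markov} with $c\ge0$ and $\pi k(m)=Q(1,\mathbf 1_m)$. The terms coming from a square cancel exactly, except for those of opposite sides. This gives (a) and (b). In (c) we have $c\ge r(1)(r(\ell-1)-r(\ell))\,\ell\ge2/\ell$.

Finally, $k(m)=-\kappa(m)\bigl(\dv1(\eta^T)-\dv1(\eta)\bigr)$, which vanishes on $\Omega_N$ by Lemma \ref{lem:drift}. On $\Omega_N^o$ the same lemma gives $\dv1=U'-U$. Here $U$ is the sum of $\kappa$ over the forbidden moves that would add $(o,4)$, and $U'$ is the sum over those that would remove $(o,0)$. When an allowed move is made, a forbidden chain containing $(o,4)$ remains addable and can only get shorter, so $U$ does not decrease. Similarly $U'$ does not increase. Hence $k\ge0$. For the flips in (d), one of $U,U'$ changes by at least $1$.
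\end{proof}

Along a chain the height is strictly monotone. By Lemma \ref{lem:tails}(a), a chain of length $\ell$ occurs at a given place with probability at most $Ce^{-c\ell}$. The chains involved in a local pair are at distance at most $2$ from one another, and $c$ is bounded by a polynomial in their lengths. Consequently, the sum of any polynomial in these lengths, over all local pairs containing a move of a given position, is tame. So is the \emph{mass}
\[
\rho_x(\eta)=\sum_{m\text{ leaves }\eta,\ x(m)=x}\kappa(m)\ell(m).
\]
Write $\bar\rho=\E_\mu\rho_0>0$.

Proposition \ref{prop:bochner} will be used as follows. Given a function $G$ on $\Omega_N^o$, solve $-\dv\nabla F=G-\E G$ and put $w=\nabla F$. Since $\curl w=0$,
\begin{equation}\label{eq:HS}
Q(w)=\Var G,\qquad \Cov(G,G')=\langle\nabla G',w\rangle,\qquad \Cov(G,\dv z)=-Q(z,w)
\end{equation}
for all $G'$ and $z$.

\subsection{Paths in the graph of moves}
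Join two moves by an edge when $c>0$. We now compare this graph with $\Z^2$.

For an absent brick $b$, let $m[b]$ be the flip that adds $b$ after all the other absent bricks below $b$ have been added. Put
\[
\hat m_x=m[(x,h(x)+2)],\qquad \hat w(x)=w(\hat m_x).
\]
If $x$ is a local minimum, $\hat m_x$ is simply the flip at $x$.

When $b'$ covers $b$, there is a canonical path from $m[b]$ to $m[b']$. First add, one at a time and in a fixed order compatible with the partial order, the remaining absent bricks below $b'$ other than $b$ and $b'$. None of them is above $b$, so these steps are parallel pairs of flips. Then pass from the flip $b$ to the move $\{b,b'\}$, and from there to the flip $b'$. Every step has $c\ge1$. In particular this gives a path from $\hat m_x$ to $\hat m_{x+e_j}$.

Such a path raises each site by at most $2$. It therefore lies in $\Omega_N^o$ when $h(o)=0$. When $h(o)=2$ we use the mirror construction, in which bricks are removed instead of added, to define $\hat m_x$, $\hat w$ and the paths.

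The \emph{shape} at $x$ is the set of absent bricks below $(x,h(x)+4)$, recorded relative to $(x,h(x))$. It determines the paths from $\hat m_x$ to its neighbors. The function $y\mapsto h(y)-h(x)+|y-x|_1$ is even-valued, nonnegative, and nondecreasing away from $x$ in each quadrant. The shape is determined by the sets where this function is $0$ and where it is at most $2$, that is, by eight Young diagrams. Let $R\ge2$ be the radius of the shape and $B$ the largest side of a square in these diagrams. Define
\[
W=R^{10}\cdot\#\{\text{shapes of radius at most $R$ with no square of side larger than $B$}\}.
\]

\begin{lemma}\label{lem:W}
We have $\sum_{\text{shapes}}R^4/W<\infty$, and $W$ is tame.
\end{lemma}

\begin{proof}
The first claim follows by grouping the shapes according to $(R,B)$. For the second, Frobenius coordinates give $\log W\le CB\log(eR/B)+C\log R$. Hence $\log W\le\theta R+C_\theta B$ for every $\theta>0$.

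By Lemma \ref{lem:tails}(a), $\PP(R>t)\le Ce^{-ct}$. A square of side $b$ in one of the diagrams has a corner quarter on which $h$ is affine with slope in $\{\pm1\}^2$. Since $B\le CN$, Lemma \ref{lem:tails}(b) gives $\PP(B>b)\le Ce^{-cb^2}$. Taking $\theta$ small bounds any given moment of $W$.
\end{proof}

\begin{lemma}\label{lem:paths}
There are tame variables $\omega_x$ with the following property. For every function $w$ on the moves of $\Omega_N^o$ there are random variables $E_x\ge0$ with $\sum_x\E E_x\le CQ(w)$ such that, on the event $h(o)=0$,
\begin{gather}
|\hat w(x+e_j)-\hat w(x)|+\sum_{m\text{ leaves }\eta,\ x(m)=x}\kappa\ell\,|w(m)-\hat w(x)|\le\omega_x\sqrt{E_x},\label{eq:grad}\\
|\hat w(o)|\le\omega_o\sqrt{E_o}.\label{eq:pin}
\end{gather}
The mirror statements hold on the event $h(o)=2$.
\end{lemma}

\begin{proof}
The path from $\hat m_x$ to $\hat m_{x+e_j}$ has at most $CR^2$ steps. Let $E_x$ contain the term $W^{-1}\sum c\,(w(m)-w(m'))^2$, where the sum runs over these steps. By Cauchy--Schwarz, the first term of \eqref{eq:grad} is at most $CR\sqrt{WE_x}$.

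The original configuration can be recovered from one step, its number in the path, the site $x$ and the shape. Given the step, there are $O(1)$ choices of $x$. So a given edge of the graph appears in $\sum_x\E E_x$ with coefficient at most $C\pi c\sum_{\text{shapes}}R^2/W$. Lemma \ref{lem:W} now gives the required bound.

The second term of \eqref{eq:grad} is handled directly by Proposition \ref{prop:bochner}(c).

For \eqref{eq:pin}, take a neighbor $y$ of $o$. Follow the path from $\hat m_o=m[(o,2)]$ to $m[(y,3)]$. Then add the remaining bricks strictly below $(o,4)$, other than $(y,3)$, by parallel steps. The last flip on this path makes $(o,4)$ addable, so it has $k\ge2$. The whole path is determined by the shape at $o$, and the same argument applies.
\end{proof}

\section{Decay of correlations}\label{sec:corr}

In this section the measure is $\mu$.

\begin{proposition}\label{prop:corr}
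Let $f,g$ be functions, bounded by $1$, of the arrows in two boxes of side $t$ at distance $M\ge10t$. Then
\[
|\Cov(f,g)|\le Ct^4(\log M)^{-9/5}.
\]
\end{proposition}

The proof needs one lemma. It is an estimate of Mermin--Wagner type, in which Lemma \ref{lem:drift} plays the role of a continuous symmetry.

\begin{lemma}\label{lem:char}
If $|u-v|_\infty\ge M$, then $\bigl|\E\,e^{i\theta(h(u)-h(v))}\bigr|\le C(\log M)^{-9/10}$, where $\theta$ is the angle $45^\circ$.
\end{lemma}

\begin{proof}
Let $\Lambda_u$ be the box of radius $M/4$ around $u$. Given the heights outside $\Lambda_u$, let $V_u$ be the conditional variance of $h(u)$, and let $p_u$ be the conditional probability that $u$ is a local minimum. Define
\[
\psi(m)=\Bigl(1-\frac{\log(1+|x(m)-u|)}{\log(M/8)}\Bigr)_+
\]
if the chain of $m$ lies in $\Lambda_u$, and $\psi(m)=0$ otherwise. On $\Omega_N$ only local pairs contribute to $Q(\psi)$, so $Q(\psi)\le C/\log M$. By \eqref{eq:Q}, and letting $N\to\infty$,
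\[
\E(\dv\psi)^2\le C/\log M .
\]

Let $q_u$ be the conditional expectation of $(\dv\psi)^2$. Conditionally, $\dv\psi$ has mean zero. Its covariance with $h(u)$ is at most $-4p_u$, because $\psi\ge0$ and $\psi=1$ on the flip at $u$. Hence $V_u\ge p_u^2/q_u$.

Next we bound $p_u$ from below. For a fixed shape of radius less than $M/4$, adding the absent bricks strictly below $(u,h(u)+2)$ is an injective map that makes $u$ a local minimum. So each such shape has conditional probability at most $p_u$. By Lemma \ref{lem:W}, at most $C\lambda$ shapes have $W\le\lambda$. Therefore, on the event $p_u<1/\lambda$, the conditional probability that $W>c\lambda$ or $R\ge M/4$ is at least $\frac12$. Thus for every $K$,
\[
\PP(p_u<1/\lambda)\le C_K\lambda^{-K}+Ce^{-cM}.
\]

Given the heights outside $\Lambda_u\cup\Lambda_v$, the variables $h(u)$ and $h(v)$ are independent and log-concave. A log-concave law on a coset of $2\Z$ with variance $V$ is unimodal, and its largest atom is at most $C/\sqrt V$. By summation by parts, its characteristic function at $\theta$ is at most $C/\sqrt V$ in modulus. So the quantity to be estimated is at most
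\[
C\lambda^2\,\E\sqrt{q_uq_v}+2\PP(p_u<1/\lambda).
\]
Take $\lambda=(\log M)^{1/20}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:corr}]
We use a two-spin representation of heights modulo $4$, in the spirit of \cite{GM}. Let $h,h'$ be conditionally independent samples of $\mu$ given the heights outside a large box. As the box grows, tail triviality shows that the law of the two configurations converges locally to $\mu\otimes\mu$.

Condition on $h+h'$ and put $D=(h-h')/2$. Then $D$ is uniform among the integer functions that vanish outside the box, change by $\pm1$ across the edges where $h+h'$ is constant, and are constant across the other edges. Such functions correspond bijectively to their reductions modulo $4$. The only additional constraint on the reduction is that no unit square carries all four residues.

Condition further on the residues at the sites where $D$ is even. Connect two sites where $D$ is odd if they are neighbors, or if they are opposite corners of a unit square whose other two corners carry different even residues. The signs $\sigma_u=\sin(2\theta D(u))$ are then constant on the resulting clusters, and they are independent and uniform on different clusters. Hence $\E\sigma_u\sigma_v=\PP(u\leftrightarrow v)$. Exchanging the roles of odd and even shows that $\E\cos(2\theta D(u))\cos(2\theta D(v))\ge0$. Adding the two relations,
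\[
\PP(u\leftrightarrow v)\le\E\cos\bigl(2\theta(D(u)-D(v))\bigr).
\]
As the box grows, the right side tends to $|\E\,e^{i\theta(h(u)-h(v))}|^2$.

Every edge on which the arrows of $h$ and $h'$ differ has exactly one endpoint where $D$ is odd. Changing the sign at that endpoint exchanges the two arrows. So $f(h)-f(h')$ is an odd function of the signs of the clusters that meet the box of $f$, and similarly for $g$. If no cluster meets both boxes, the product of the two differences has conditional mean zero. Now sum the bound of Lemma \ref{lem:char}, squared, over $u$ and $v$ in the two boxes.
\end{proof}

\section{Asymptotics of linear statistics}\label{sec:limit}

Fix the test function $\varphi$. Choose a box $\Lambda$ of side $O(L)$ and an even site $o\in\Lambda$, so that $o$ and $\partial\Lambda$ are at distance at least $L$ from the supports of all rescaled test functions used below. On $\Omega_N^o$ put
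\[
\Phi=L^{-2}\sum_x\varphi(x/L)\bigl(h(x)-s\cdot(x-o)\bigr).
\]
By Poisson summation, $\sum_x\varphi(x/L)$ decays faster than any power of $L$. So $\Phi-\Phi_L(\varphi)=o(1)$ uniformly, and $\E\Phi=o(1)$.

\subsection{Averaging the mass}
\begin{lemma}\label{lem:mass}
Uniformly in the function $w$ on the moves of $\Omega_N^o$,
\begin{gather}
\langle\nabla\Phi,w\rangle=2\bar\rho\,L^{-2}\sum_x\varphi(x/L)\,\E\hat w(x)+o(1)\sqrt{Q(w)},\label{eq:mass}\\
L^{-2}\sum_{x\in\Lambda}|\E\hat w(x)|\le C\sqrt{Q(w)\log L}.\label{eq:logbound}
\end{gather}
\end{lemma}

\begin{proof}
Assume $Q(w)=1$. We treat the moves that leave a state with $h(o)=0$. The remaining moves are indexed by the state they enter and are treated by the mirror argument.

Let $\|\cdot\|_p$ denote the $L^p$ norm with respect to the configuration and a uniform site of $\Lambda$. Let $Z$ be the average of $\hat w$ over $\Lambda$. By \eqref{eq:grad} and H\"older's inequality, the lattice gradient of $\hat w$ has $\|\cdot\|_{3/2}$ norm at most $C/L$. The Poincar\'e inequality gives
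\begin{equation}\label{eq:poinc}
\|\hat w-Z\|_{3/2}\le C .
\end{equation}
Averaging over nearly straight lattice paths from $o$ to the sites of $\Lambda$, and using \eqref{eq:grad} and \eqref{eq:pin}, we get
\begin{equation}\label{eq:Z}
|Z|\le\Xi\,\Bigl(\sum_xE_x\Bigr)^{1/2},\qquad \Xi^2=C\sum_{x\in\Lambda}\frac{\omega_x^2}{(1+|x-o|)^2}.
\end{equation}
By Minkowski's inequality, $\|\Xi\|_q\le C_q\sqrt{\log L}$ for every $q$. This proves \eqref{eq:logbound}, and also $\|\hat w\|_{3/2}\le C\sqrt{\log L}$.

For a move $m$, $\nabla\Phi(m)$ is $2L^{-2}$ times the average of $\varphi(\cdot/L)$ along its chain. Replace this average by $\varphi(x(m)/L)$, and replace $w(m)$ by $\hat w(x(m))$. By the bounds above and \eqref{eq:grad}, the error is $O(L^{-1}\sqrt{\log L})$. Chains that join the support to $o$ or to $\Lambda^c$ have exponentially small probability in their length. They are negligible, because \eqref{eq:grad} and \eqref{eq:pin} bound the $L^{3/2}$ norm of $\hat w(x)$ by $C(1+|x-o|)$.

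With $g_x=\rho_x-\bar\rho$ and $\bar G=L^{-2}\sum_x\varphi(x/L)g_x$, it remains to show that
\[
L^{-2}\sum_x\varphi(x/L)\,\E\bigl[g_x(\hat w(x)-Z)\bigr]+\E[\bar GZ]=o(1).
\]

In the first term, replacing $g_x$ by its average over a $t\times t$ square costs $O(t/L)$. By the ergodic theorem, this average is small in $L^3$ when $t$ is large. So \eqref{eq:poinc} shows that the first term is $o(1)$.

For the second term, discard from $\rho_x$ the chains longer than $(\log\log L)^2$. This changes it by less than any power of $1/\log L$ in $L^2$. Proposition \ref{prop:corr} then gives $\E_\mu\bar G^2\le C(\log L)^{-17/10}$. Since $\bar G$ is tame, interpolation gives $\|\bar G\|_{2+\epsilon}\le C(\log L)^{-4/5}$ for some $\epsilon>0$. By \eqref{eq:Z} and H\"older's inequality, $|\E[\bar GZ]|\le C(\log L)^{-4/5+1/2}$.
\end{proof}

\subsection{The effective conductivity}
The graph of moves and the coefficients $c$ also make sense in infinite volume. A \emph{current} is a translation covariant antisymmetric function $\Theta(m,m')$ on the edges of this graph. Let $\HH$ be the Hilbert space of currents with
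\[
\|\Theta\|^2=\frac12\,\E_\mu\sum_{m\text{ leaves }\eta,\ x(m)=0}\ \sum_{m'}c(m,m')\,\Theta(m,m')^2<\infty ,
\]
and write $(\cdot,\cdot)$ for its inner product. For a function $f$ of a move, put $df(m,m')=f(m')-f(m)$. Call $f$ \emph{local} if it is bounded and translation invariant, and depends only on the chain and on the arrows within a fixed distance of the position. The following elements of $\HH$ will be used.
\begin{itemize}
\item The differentials $dx_1,dx_2$ of the position.
\item The differentials of local functions. Let $\GG$ be their closure.
\item The \emph{circulations}. Take a cycle of the graph that is present on a cylinder event, put $\pm1/c$ on its edges on that event, and sum over translations. Let $\CC$ be their closed span. Then $\CC^\perp$ consists of the \emph{closed} currents, those that sum to zero along every cycle.
\item The currents $Y_1,Y_2$ defined by
\[
(Y_j,\Theta)=\E_\mu\bigl[\text{sum of $\Theta$ along the path from $\hat m_0$ to $\hat m_{e_j}$}\bigr].
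\]
\end{itemize}
The proof of Lemma \ref{lem:paths} shows that the last functional is bounded. It also shows that $Y_j$ is the limit in $\HH$ of the currents $Y_j^t$ obtained by keeping only shapes of radius at most $t$.

By stationarity $Y_j\perp\GG$. Also $\CC\perp\GG$, $dx_i\perp\CC$ and $(Y_j,dx_i)=\delta_{ij}$. Proposition \ref{prop:closed} states that a closed current orthogonal to $Y_1$ and $Y_2$ belongs to $\GG$. Therefore
\[
\GG^\perp=\CC+\operatorname{span}(Y_1,Y_2).
\]

Let $J_i$ be the projection of $dx_i$ onto $\GG^\perp$, and put $a_{ij}=(J_i,J_j)=(J_i,dx_j)$. Since $(Y_j,J_i)=\delta_{ij}$, the $J_i$ are linearly independent, so $a$ is positive definite. Pairing with $dx_j$ identifies the coefficients in
\begin{equation}\label{eq:decomp}
J_i\in\sum_ja_{ij}Y_j+\CC .
\end{equation}
The mirror versions of $Y_j$ also lie in $\GG^\perp$ and have the same pairing with $dx_i$. They therefore differ from $Y_j$ by elements of $\CC$, and \eqref{eq:decomp} holds for them too. Define $S=a/(4\bar\rho^2)$, that is,
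\begin{equation}\label{eq:S}
\xi\cdot S\xi=\frac1{4\bar\rho^2}\ \inf_{f\text{ local}}\|\xi_1dx_1+\xi_2dx_2+df\|^2 .
\end{equation}

\begin{lemma}\label{lem:test}
Suppose $2\bar\rho\,\varphi=-\sum_{i,j}a_{ij}\partial_i\partial_ju$ with $u\in C_c^\infty(\R^2)$, and let $\epsilon>0$. There are local functions $\chi_1,\chi_2$ such that
\[
z(m)=u(x(m)/L)+L^{-1}\sum_i\partial_iu(x(m)/L)\,\chi_i(m)
\]
satisfies $\Var(\Phi+\dv z)\le C\epsilon^2+o(1)$ on $\Omega_N^o$. The constant $C$ does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
By \eqref{eq:decomp} we can choose local functions $\chi_i$, finite linear combinations $\Gamma_i$ of circulations, and a large $t$, such that
\begin{equation}\label{eq:approx}
dx_i+d\chi_i=\sum_ja_{ij}Y_j^t+\Gamma_i+\Theta_i,\qquad\|\Theta_i\|\le\epsilon .
\end{equation}
The same holds for the mirror version, with the same $\chi_i$. Every term here depends on finitely many arrows, up to exponentially small tails. So \eqref{eq:approx} can be read on the torus, where the norms converge as $N\to\infty$.

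Let $w$ be arbitrary with $Q(w)=1$, and compute $Q(z,w)$ from \eqref{eq:markov}. The terms with $k$, and the pairs whose cell involves the site $o$, contribute only if some chain has length at least $cL$. By Cauchy--Schwarz they are $o(1)$. The remaining pairs lie in one of the two copies of $\Omega_N$. On them Taylor's formula gives
\[
dz=L^{-1}\sum_i\partial_iu(x(m)/L)\,(dx_i+d\chi_i)
\]
up to an error of energy $O(L^{-2})$.

Insert \eqref{eq:approx} on the copy $h(o)=0$, and its mirror version on the copy $h(o)=2$. On each cycle and each path, replace the factor $\partial_iu$ by its value at the base point. This is another error of energy $O(L^{-2})$. The cycles then contribute exactly zero, since $dw$ sums to zero along a cycle. The currents $\Theta_i$ contribute at most $C\epsilon+o(1)$. By \eqref{eq:grad}, restoring the paths whose shape has radius larger than $t$ costs at most $C\epsilon$, if $t$ was chosen large enough. Hence
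\[
Q(z,w)=L^{-1}\sum_{x}\sum_{i,j}a_{ij}\,\partial_iu(x/L)\,\E\bigl[\hat w(x+e_j)-\hat w(x)\bigr]+O(\epsilon)+o(1).
\]
Sum by parts, using \eqref{eq:logbound} for the discretization error, and compare with \eqref{eq:mass}. This gives, for every $w$,
\[
|\langle\nabla\Phi,w\rangle-Q(z,w)|\le(C\epsilon+o(1))\sqrt{Q(w)} .
\]
Now apply \eqref{eq:HS} to $G=\Phi+\dv z$. For the corresponding $w$, the left side equals $\Var G$, and $Q(w)=\Var G$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
First let $\varphi$, $u$ and $z$ be as in Lemma \ref{lem:test}, and put $G=\Phi+\dv z$. Then $\E G=o(1)$. For a function $g$ with bounded first and second derivatives,
\[
\E[\Phi g(\Phi)]=\E[G\,g(\Phi)]+\langle z,\nabla g(\Phi)\rangle .
\]
A move changes $\Phi$ by $O(\ell L^{-2})$, and $z=u(x(m)/L)+O(1/L)$. So by Taylor's formula and the ergodic theorem,
\begin{align*}
\langle z,\nabla g(\Phi)\rangle&=\E\Bigl[g'(\Phi)\cdot2L^{-2}\sum_x\rho_x\,u(x/L)\varphi(x/L)\Bigr]+o(1)\\
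&=\E[g'(\Phi)]\cdot2\bar\rho\int u\varphi+o(1).
\end{align*}
Since $\hat u(\xi)=2\bar\rho\,\hat\varphi(\xi)/(\xi\cdot a\xi)$, we have $2\bar\rho\int u\varphi=v(\varphi)$.

Take $g(x)=x$ and let $\epsilon\to0$. This gives $\E\Phi^2\to v(\varphi)$. Next take $g(x)=e^{i\lambda x}$. The characteristic function $\psi$ of any subsequential limit then satisfies $\psi'(\lambda)=-v(\varphi)\lambda\psi(\lambda)$, so the limit is Gaussian. As $N\to\infty$ is taken first, these are statements about $\Phi_L(\varphi)$ under $\mu$. The theorem is proved for this class of $\varphi$.

A general $\varphi$ of integral zero is the divergence of a smooth compactly supported vector field $f$. Apply \eqref{eq:HS} to $G=\Phi$, and sum by parts in \eqref{eq:mass}. By \eqref{eq:grad},
\[
\sum_x|\E\hat w(x+e_j)-\E\hat w(x)|^2\le CQ(w),
\]
and therefore
\begin{equation}\label{eq:apriori}
\limsup_{L\to\infty}\Var\Phi_L(\varphi)\le C\|f\|_{L^2}^2
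\end{equation}
with $C$ independent of $f$. Clearly also $v(\varphi)\le C\|f\|_{L^2}^2$.

The fields $a\nabla u+\nabla^\perp u'$ with $u,u'\in C_c^\infty(\R^2)$ are dense in $L^2(\R^2;\R^2)$, and their divergences belong to the class already treated. Approximating $f$ by such fields and applying \eqref{eq:apriori} to the difference completes the proof. \qed

\appendix

\section{Tail estimates}\label{app:tails}

The first estimate is the martingale bound of \cite{CEP}. The second is needed because the number of shapes grows exponentially with their perimeter.

\begin{lemma}\label{lem:tails}
For the uniform measure on $\Omega_N$ with $N$ large, and hence for $\mu$, the following hold.
\begin{enumerate}[(a)]
\item $\PP\bigl(|h(y)-h(x)-s_N\cdot(y-x)|\ge t\bigr)\le2\exp\bigl(-t^2/(8|y-x|_1)\bigr)$.
\item If $b\le N/2$ and $p\in\{\pm1\}^2$, the probability that $h$ is affine with slope $p$ on a given $b\times b$ square is at most $Ce^{-cb^2}$.
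\end{enumerate}
\end{lemma}

\begin{proof}
(a) By translation invariance, $h(y)-h(x)$ has mean $s_N\cdot(y-x)$. Reveal the heights along a shortest path from $x$ to $y$. By monotonicity in the boundary values and invariance under adding $2$, each revealed value changes the conditional mean by at most $2$. Apply Azuma's inequality.

(b) Fix the height at one corner of the square. Apply (F2) to the heights at the sites that are not in the interior of the square. For such data $y$, let $\mathcal Z(y)$ be the number of extensions to an element of $\Omega_N$. Let $f$ be the indicator of the admissible data that are affine with slope $p$ on the boundary of the square; these have exactly one extension. Let $g(y)=\mathcal Z(y)$ if the boundary values of $y$ are within $\epsilon b$ of the plane of slope $s$, and $g(y)=0$ otherwise. By (a), $\sum g\ge|\Omega_N|/2$ for large $b$.

If $f(x)g(y)>0$, both rounded midpoints of $x$ and $y$ have boundary values within $\epsilon b+2$ of the plane of slope $(p+s)/2$. Since $\ent$ is nonnegative and strictly concave, $2\ent((p+s)/2)>\ent(s)$. So for small $\epsilon$ and large $b$, (F1) gives
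\[
e^{cb^2}f(x)g(y)\le\mathcal Z\big(\lfloor\tfrac{x+y}2\rfloor\big)\,\mathcal Z\big(\lceil\tfrac{x+y}2\rceil\big).
\]
By (F2), $e^{cb^2}\sum f\sum g\le|\Omega_N|^2$. Hence $\sum f\le2e^{-cb^2}|\Omega_N|$.
\end{proof}

\section{Closed currents}\label{app:closed}

\begin{proposition}\label{prop:closed}
If $\Theta\in\HH$ is closed and $(\Theta,Y_1)=(\Theta,Y_2)=0$, then $\Theta\in\GG$.
\end{proposition}

\begin{proof}
A sequence that is bounded in $\HH$ and converges in measure converges weakly, and $\GG$ is weakly closed. It therefore suffices to approximate in this sense. We first approximate $\Theta$ by differentials of bounded functions, and then approximate those by differentials of local functions.

\emph{Step 1.} Since $\Theta$ is closed, $\Theta=d\Psi$ on each connected component of the graph. The differences $\Psi(\hat m_y)-\Psi(\hat m_x)$ have stationary integrable increments of mean zero. By the ergodic theorem,
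\begin{equation}\label{eq:sublin}
\E\,|\Psi(\hat m_y)-\Psi(\hat m_0)|=o(|y|).
\end{equation}

Let $p_0$ be a smooth probability density supported in the unit disc. Let $P_0\ge0$ be smooth, compactly supported, and equal to $1$ on the disc of radius $2$. For $n\ge1$ put
\[
p(y)=n^{-2}p_0(y/n),\qquad P(y)=n^{-2}P_0(y/n),\qquad A_x=1+\sum_yP(y-x)\rho_y .
\]
Write $[\,\cdot\,]_n$ for truncation to $[-n,n]$. For a move $m$ that leaves $\eta$ and has position $x$, define
\[
f_n(m)=\frac1{A_x}\sum_{y\text{ local minimum of }\eta}p(y-x)\,\bigl[\Psi(m)-\Psi(\hat m_y)\bigr]_n .
\]
This function is translation invariant, and $|f_n|\le Cn$.

Along an edge $(m,m')$, the configuration that the move leaves changes by at most two chains $T'$. The difference $df_n(m,m')$ splits into five parts. We check that each has bounded energy.

\begin{enumerate}[(i)]
\item \emph{The change of $\Psi(m)$.} This contributes at most $C|\Theta(m,m')|$.

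\item \emph{The change of $\Psi(\hat m_y)$, for $y$ at distance more than $1$ from $T'$.} This change is the value $\theta_y(T')$ of $\Theta$ on a parallel pair. Put $\mathcal E_y=\sum_{T'}r(T')\theta_y(T')^2$, so that $\E\mathcal E_0\le C\|\Theta\|^2$. By Proposition \ref{prop:bochner}(a) and Cauchy--Schwarz, the energy of this part on parallel pairs is at most
\[
C\,\E\Bigl[\frac{\rho_0}{A_0^2}\sum_yp(y)\mathcal E_y\Bigr]=C\,\E\Bigl[\mathcal E_0\sum_xp(-x)\frac{\rho_x}{A_x^2}\Bigr]\le C\|\Theta\|^2 .
\]
The last step uses $A_x\ge\max\{1,\,c\sum_{x'}p(-x')\rho_{x'}\}$ whenever $p(-x)>0$.

On a local pair, the square of this part is at most $C\min\{n^2,\,n^{-2}\sum_y\theta_y(T')^2\}$. The total conductance $X$ of the local pairs involving $T'$, divided by $r(T')$, is tame. Use the second bound when $X\le n$ and the first when $X>n$. The resulting energy is $O(1/n)$.

\item \emph{The terms with $y$ within distance $1$ of $T'$.}

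\item \emph{The change of $A_x$ at fixed $x$.} Each of the parts (iii) and (iv) is at most $1/n$ times a polynomial in the lengths of the monotone runs near $T'$. Both vanish unless $T'$ or one of these runs comes within distance $Cn$ of $x$. There are $O(n^2)$ locations, so the energy is bounded.

\item \emph{The change of $x$.} This occurs only on local pairs. Since $\sum_y|p(y+e_j)-p(y)|\le C/n$, and likewise for $P$, this part is at most $|x(m)-x(m')|$ times a tame variable.
\end{enumerate}

Thus $df_n$ is bounded in $\HH$. Now fix the chains of $m$ and $m'$ and let $n\to\infty$. The parts (ii)--(iv) tend to zero in probability by the bounds above. By \eqref{eq:sublin}, the average over $y$ of $|[\Psi(m)-\Psi(\hat m_y)]_n|/n$ tends to zero in probability. Hence part (v) tends to zero, and the truncation affects a vanishing fraction of the terms. By the ergodic theorem, part (i) tends to a positive constant times $\Theta(m,m')$. So $\Theta$ is a weak limit of differentials of bounded functions.

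\emph{Step 2.} Let $f$ be bounded and translation invariant, with $df\in\HH$. Let $f^t$ be the conditional expectation of $f$ given the chain of the move and the arrows in the box of radius $t$ around its position. The function
\[
\bar f_n=\frac1n\sum_{n<t\le2n}f^t
\]
is local, and it converges to $f$ in measure by martingale convergence. Its energy on local pairs is bounded because $f$ is bounded.

Consider a parallel pair in which the configuration changes by the chain $T'$. If $T'$ and its neighboring sites lie inside the box of radius $t$, then $df^t$ is a conditional expectation of $df$, because the move $T'$ preserves $\mu$. By Jensen's inequality these terms have energy at most $\|df\|^2$. If $T'$ and its neighboring sites lie outside the box, then $df^t=0$.

At most $\ell(T')+4$ values of $t$ remain. They contribute at most $C\ell(T')/n$ to $d\bar f_n$, and only when $T'$ comes within distance $2n+2$ of the position. Summing the squares over $O(n^2)$ locations gives a bounded energy. So $d\bar f_n\to df$ weakly, and $df\in\GG$.
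\end{proof}

\begin{thebibliography}{DHLRR}

\bibitem[Ag]{Ag} A. Aggarwal, \emph{Universality for lozenge tiling local statistics}, Ann. of Math. 198 (2023).

\bibitem[BCDP]{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. 232 (2006).

\bibitem[BGG]{BGG} G. Borot, V. Gorin, A. Guionnet, \emph{Macroscopic asymptotics in discrete beta-ensembles and random tilings}, arXiv:2601.16377.

\bibitem[CEP]{CEP} H. Cohn, N. Elkies, J. Propp, \emph{Local statistics for random domino tilings of the Aztec diamond}, Duke Math. J. 85 (1996).

\bibitem[CPST]{CPST} N. Chandgotia, R. Peled, S. Sheffield, M. Tassy, \emph{Delocalization of uniform graph homomorphisms from $\Z^2$ to $\Z$}, Comm. Math. Phys. 387 (2021).

\bibitem[DHLRR]{DHLRR} H. Duminil-Copin, M. Harel, B. Laslier, A. Raoufi, G. Ray, \emph{Logarithmic variance for the height function of square-ice}, Comm. Math. Phys. 396 (2022).

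\bibitem[DKLM]{DKLM} H. Duminil-Copin, K. Kozlowski, P. Lammers, I. Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, preprint (2026).

\bibitem[GM]{GM} A. Glazman, I. Manolescu, \emph{Uniform Lipschitz functions on the triangular lattice have logarithmic variations}, Comm. Math. Phys. 381 (2021).

\bibitem[GMT]{GMT} A. Giuliani, V. Mastropietro, F. L. Toninelli, \emph{Non-integrable dimers: universal fluctuations of tilted height profiles}, Comm. Math. Phys. 377 (2020).

\bibitem[GOS]{GOS} G. Giacomin, S. Olla, H. Spohn, \emph{Equilibrium fluctuations for $\nabla\varphi$ interface model}, Ann. Probab. 29 (2001).

\bibitem[HS]{HS} B. Helffer, J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. 74 (1994).

\bibitem[Hu]{Hu} J. Huang, \emph{Height fluctuation for lozenge tilings of polygons}, arXiv:2609.04789.

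\bibitem[Ke]{Ke} R. Kenyon, \emph{Height fluctuations in the honeycomb dimer model}, Comm. Math. Phys. 281 (2008).

\bibitem[KL]{KL} B. Klartag, J. Lehec, \emph{Poisson processes and a log-concave Bernstein theorem}, Studia Math. 247 (2019).

\bibitem[KOS]{KOS} R. Kenyon, A. Okounkov, S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006).

\bibitem[LRS]{LRS} M. Luby, D. Randall, A. Sinclair, \emph{Markov chain algorithms for planar lattice structures}, SIAM J. Comput. 31 (2001).

\bibitem[LT]{LT} B. Laslier, F. L. Toninelli, \emph{Lozenge tiling dynamics and convergence to the hydrodynamic equation}, Comm. Math. Phys. 358 (2018).

\bibitem[M]{M} S. Mkrtchyan, \emph{Scaling limits of random skew plane partitions with arbitrarily sloped back walls}, Comm. Math. Phys. 305 (2011).

\bibitem[NS]{NS} A. Naddaf, T. Spencer, \emph{On homogenization and scaling limit of some gradient perturbations of a massless free field}, Comm. Math. Phys. 183 (1997).

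\bibitem[OR]{OR} A. Okounkov, N. Reshetikhin, \emph{Random skew plane partitions and the Pearcey process}, Comm. Math. Phys. 269 (2007).

\bibitem[Sh]{Sh} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).

\bibitem[V]{V} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, Pitman Res. Notes Math. 283 (1993).

\end{thebibliography}

\end{document}
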